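\documentclass[10pt, reqno]{amsart}

\usepackage[left=1.25in, right=1.25in, top=1.5in, bottom=1.5in]{geometry}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\step}[1]{\medskip \noindent {\em Step #1.\/}}
\newcommand{\A}{\mathbf A}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\renewcommand{\P}{\mathbf P}
\newcommand{\Ho}{\mathrm H}
\newcommand{\h}{\mathrm h}
\newcommand{\ls}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
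\DeclareMathOperator{\cores}{cor}

\begin{document}

\title{Noncrossed products over function fields of dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every function field of transcendence degree at least four, over any ground field, is the center of a division algebra with no Galois maximal subfield. The degree may be any integer which is invertible in the field and is not cube-free. In particular, there are noncrossed products over $\C(x,y,z,w)$. Over algebraically closed ground fields, this improves the bound of six due to Reichstein and Youssin, and it allows the center to be prescribed.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:introduction}

\subsection{The crossed product problem}

A central division algebra $D$ of degree $N$ over a field $K$ always contains a separable extension of $K$ of degree $N$. It is a \emph{crossed product} if this extension can be chosen Galois, and a \emph{noncrossed product} otherwise. Over local and global fields, all division algebras are crossed products. The first noncrossed products were found by Amitsur \cite{amitsur}. They are generic division algebras, whose centers have large transcendence degree.

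Since then it has been a standing problem to decide which of the fields of arithmetic and geometry carry noncrossed products; see \cite{abgv} for a survey. Brussel constructed examples over $\Q(t)$ \cite{brussel}, and Brussel, McKinnie and Tengan did so over function fields of smooth $p$-adic curves \cite{bmt}. These constructions depend on a shortage of roots of unity, so they do not apply in the geometric case.

\begin{question}
\label{q:main}
Let $K$ be a function field of transcendence degree $d$ over an algebraically closed field. Is there a noncrossed product with center $K$?
\end{question}

\noindent
For $d \leq 1$ there is none, by Tsen's theorem. Reichstein and Youssin \cite{ry} constructed, in characteristic $0$, fields with $d = 6$ which carry noncrossed products. To our knowledge, no smaller value of $d$ has been obtained since. Their field $K$ is an output of the construction, and is not given in advance.

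\subsection{Noncrossed products over function fields}

We answer Question~\ref{q:main} for every $K$ with $d \geq 4$. No hypothesis on the ground field is needed.

\begin{theorem}
\label{thm:main}
Let $K$ be a function field of transcendence degree at least $4$ over a field. Let $p$ be a prime which is invertible in $K$, and let $n \geq 3$. There is a central division algebra $D$ over $K$, of degree and period $p^n$, such that $D \otimes_K K'$ is a noncrossed product for every finite extension $K'/K$ of degree prime to $p$.
\end{theorem}

The range of $n$ is optimal, since division algebras of degree $p$ or $p^2$ become crossed products after an extension of degree prime to $p$ \cite{rs}.

\begin{corollary}
\label{cor:degrees}
Let $K$ be a function field of transcendence degree at least $4$ over a field. If $m > 0$ is invertible in $K$ and is divisible by the cube of a prime, then there is a noncrossed product of degree $m$ with center $K$.
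\end{corollary}

Both results hold as well for the fraction field of a power series ring in at least four variables (Theorem~\ref{thm:regular}). We do not settle Question~\ref{q:main} for $d = 2$ or $d = 3$.

\subsection{An obstruction from surfaces}

The usual way to exclude Galois maximal subfields goes back to Amitsur, and was cast in terms of valuations by Jacob and Wadsworth \cite{jw}. One finds two localizations of $D$ whose maximal subfields have no Galois group in common. For example, a totally ramified symbol algebra of degree $p^3$ forces a group of rank at most $2$, while a totally ramified product of three symbol algebras of degree $p$ forces $(\Z/p)^3$. The second algebra requires six variables.

We use instead $p + 2$ valuations with a common coarsening. The coarsening identifies a subgroup of the character group of any Galois maximal subfield with a fixed plane $U \simeq (\Z/p)^2$. One of the valuations provides this identification, and each of the others excludes one line in $U$.

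\begin{theorem}
\label{thm:laurent_intro}
Let $N = p^n$ with $n \geq 3$. Every function field of transcendence degree at least $2$ and characteristic different from $p$ has a finite extension $k$, containing a primitive $N$th root of unity and elements $g, h, u_1, u_2$, such that
\[
	(g,h)_N + (u_1,t)_p + (u_2,x)_p \in \Br(k\ls{x}\ls{t})
\]
is the class of a noncrossed product of degree $N$.
\end{theorem}

Algebras of this shape have been studied when $k$ is a global field, by Brussel \cite{brussel} for one Laurent variable, and by Coyette \cite{coyette} and Hanke--Neftin--Sonn \cite{hns} for several. As in their work, the obstruction is a collection of local conditions on $k$ which no Galois extension can meet. The conditions used here are compatible with the presence of all roots of unity.

\subsection{Lifting with fixed degree}

To deduce Theorem~\ref{thm:main}, we must lift an algebra from a henselization of $K$ to $K$ itself. Lifting the three symbols separately would produce an algebra of degree $p^2N$. We keep the degree equal to $N$ by first lifting a maximal subfield, and then lifting each symbol to a corestriction which is split by that subfield. This is an explicit form of the weak approximation property for $R$-trivial points of tori, due to Colliot-Th\'el\`ene and Sansuc \cite{cts}.

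\subsection{Organization of the paper}

In \S\ref{sec:galois}, we collect what we need about valuations and splitting fields. In \S\ref{sec:surfaces}, we construct Brauer classes on surfaces with prescribed local behavior. In \S\ref{sec:obstruction}, we prove Theorem~\ref{thm:laurent_intro}. In \S\ref{sec:function_fields}, we establish the lifting result, and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:degrees}.

\subsection{Conventions}

A \emph{function field} is a finitely generated extension of a ground field. Throughout, $p$ is a prime and $N = p^n$ with $n \geq 1$. All fields, including residue fields of valuations, have characteristic different from $p$. Discrete valuations have value group $\Z$, and $\Z^m$ is ordered lexicographically. We write $F^\times/m$ for $F^\times/F^{\times m}$.

If $F$ contains the group $\mu_N$ of $N$th roots of unity, we fix a generator $\zeta$. For $m \mid N$, we write $(a,b)_m \in \Br(F)$ for the class of the symbol algebra with generators $i,j$ and relations $i^m = a$, $j^m = b$, $ij = \zeta^{N/m}ji$. Symbols are bimultiplicative and antisymmetric, and $(a,b)_m = (N/m) \cdot (a,b)_N$. We refer to \cite{gs} for the Brauer group and to \cite{ep} for valuations.

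\section{Galois splittings}
\label{sec:galois}

In \S\ref{ssec:base_change}, we introduce a version of Galois maximal subfields which allows for extensions of degree prime to $p$. In \S\ref{ssec:residues}, we recall two facts about henselian fields. In \S\ref{ssec:totally_ramified}, we treat totally ramified algebras.

\subsection{Base change}
\label{ssec:base_change}

\begin{definition}
A \emph{Galois splitting} of $\alpha \in \Br(K)$ is a tower of fields $K \subseteq K' \subseteq L$ such that $[K':K]$ is finite and prime to $p$, the extension $L/K'$ is Galois of degree $N$, and $\alpha_L = 0$. Its \emph{group} is $\Gal(L/K')$.
\end{definition}

Let $D$ be a central division algebra of degree $N$ over $K$. It remains a division algebra over every extension $K'$ of degree prime to $p$. Its class has no Galois splitting if and only if all of the algebras $D \otimes_K K'$ are noncrossed products.

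\begin{lemma}
\label{lem:base_change}
Let $K \subseteq K' \subseteq L$ be a Galois splitting of $\alpha$, and let $F/K$ be a field extension with $\ind(\alpha_F) = N$. There is a compositum $F'$ of $F$ and $K'$ such that
\[
	F \subseteq F' \subseteq L \otimes_{K'} F'
\]
is a Galois splitting of $\alpha_F$ with the same group.
\end{lemma}

\begin{proof}
The $F$-algebra $K' \otimes_K F$ has dimension prime to $p$. Hence so does one of its local factors, and so does the residue field $F'$ of that factor. Then $\ind(\alpha_{F'}) = N$. Each factor of the \'etale $F'$-algebra $L \otimes_{K'} F'$ splits $\alpha_{F'}$, and therefore has degree at least $N$. So there is only one factor.
\end{proof}

\subsection{Residues}
\label{ssec:residues}

For a finite extension of henselian valued fields, the ramification index and the residue degree divide the degree, by Ostrowski's lemma. We use this without further comment. We also need the following consequence of Witt's description of the Brauer group of a discretely valued field.

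\begin{lemma}
\label{lem:residue}
Let $(F,v)$ be a henselian discretely valued field containing $\mu_N$, with residue field $\kappa$. Let $\alpha_0$ be a sum of symbols whose entries are units.
\begin{enumerate}[label=\normalfont{(\arabic*)}]
	\item The class $\alpha_0$ vanishes if and only if its reduction in $\Br(\kappa)$ vanishes.
	\item If $u$ is a unit and $\alpha_0 + (u,c)_m = 0$, then $\bar u^{v(c)} \in \kappa^{\times m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is an exact sequence
\[
	0 \longrightarrow \Br(\kappa)[N] \longrightarrow \Br(F)[N] \overset{\partial}{\longrightarrow} \Ho^1(\kappa, \Z/N).
\]
The first map sends the reduction of $\alpha_0$ to $\alpha_0$. Up to sign, $\partial(u,c)_m$ is the Kummer character of $\bar u^{v(c)} \in \kappa^\times/m$.
\end{proof}

\subsection{Totally ramified algebras}
\label{ssec:totally_ramified}

Suppose that $\mu_N \subseteq F'$, and that $L/F'$ is abelian of degree $N$ with group $G$. The \emph{Kummer group} of $L/F'$ is the kernel $\Delta$ of $F'^\times/N \to L^\times/N$. One has $\Delta \simeq \Hom(G,\mu_N)$ and $L = F'(\Delta^{1/N})$. The next lemma is a special case of results of Tignol--Amitsur \cite{ta} and Tignol--Wadsworth \cite{tw}. We give the short proof.

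\begin{lemma}
\label{lem:totally_ramified}
Let $(F,\omega)$ be a henselian valued field with value group $\Z^m$, containing $\mu_N$. Let
\[
	\alpha = (a_1,b_1)_{n_1} + \dots + (a_r,b_r)_{n_r}, \qquad n_1 \cdots n_r = N,
\]
and suppose that the $2r$ vectors $\omega(a_i), \omega(b_i)$ are linearly independent modulo $p$. Let $H \subseteq (\Q/\Z_{(p)})^m$ be the subgroup generated by the $\omega(a_i)/n_i$ and the $\omega(b_i)/n_i$.
\begin{enumerate}[label=\normalfont{(\arabic*)}]
	\item The index of $\alpha$ is $N$.
	\item If $F \subseteq F' \subseteq L$ is a Galois splitting of $\alpha$, then its group is abelian, and $c \mapsto \omega(c)/N$ embeds the Kummer group of $L/F'$ in $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F'/F$ have degree prime to $p$. Its value group $\Gamma$ lies between $\Z^m$ and $\Z_{(p)}^m$, so the $\omega(a_i), \omega(b_i)$ are independent in $\Gamma/p\Gamma$. Let $A$ be the tensor product of the symbol algebras over $F'$. Give its generators the values $\omega(a_i)/n_i$ and $\omega(b_i)/n_i$. By independence, the $N^2$ monomials in the standard basis of $A$ have distinct values modulo $\Gamma$. Hence each nonzero element of $A$ has a unique term of least value, and the least term of a product is the product of the least terms. It follows that $A$ is a division algebra, which proves (1). It also follows that $\omega$ extends to a valuation on $A$ with the same residue field $\kappa$ as $F'$.

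For (2), embed $L$ in $A$. By the Skolem--Noether theorem, $G = \Gal(L/F')$ preserves $\omega|_L$. It acts trivially on $\kappa$, so there is a homomorphism
\[
	\rho \colon G \to \Hom(L^\times, \kappa^\times), \qquad \rho(\sigma)(y) = \overline{\sigma(y)/y}.
\]
Suppose that $\sigma \in \ker \rho$ has order $e > 1$. Choose $y \neq 0$ of the form $\sigma(z) - z$. Then $\sum_{j < e} \sigma^j(y)/y = 0$, and reducing gives $e = 0$ in $\kappa$. This is impossible, as $e$ is a power of $p$. Thus $\rho$ is injective and $G$ is abelian.

Let $c \in F'^\times$ have an $N$th root $y \in L$. Then $\omega(c)/N = \omega(y)$ lies in $\omega(A^\times)$, so its class lies in $H$. Suppose that this class is zero. Since $\omega(A^\times)/\Gamma$ is a $p$-group and $\Z_{(p)}^m/\Gamma$ has no $p$-torsion, we get $\omega(y) \in \Gamma$. After scaling by $F'^\times$, we may assume that $y$ is a unit. Each $\sigma(y)/y$ is then an $N$th root of unity with residue $1$, so $y \in F'$.
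\end{proof}

\section{Brauer classes on surfaces}
\label{sec:surfaces}

In \S\ref{ssec:admissible}, we list the local conditions which produce the obstruction. In \S\ref{ssec:closed_points}, we prove an approximation lemma for closed points, and in \S\ref{ssec:existence} we use it to meet the conditions. From now on, $n \geq 3$ and $q = N/p$.

\subsection{Admissible triples}
\label{ssec:admissible}

\begin{definition}
\label{def:admissible}
Let $k$ be a field containing $\mu_N$. Let $u_1, u_2 \in k^\times$ generate a subgroup $U \subseteq k^\times/p$ of order $p^2$, and let $\beta = (g,h)_N \in \Br(k)$ be a symbol. The triple $(u_1,u_2,\beta)$ is \emph{admissible} if the following conditions hold:
\begin{enumerate}[label=(A\arabic*)]
	\item \label{A1} There is an extension $k_0/k$, with a henselian valuation whose value group is $\Z^2$, such that $u_1$ and $u_2$ have values $(1,0)$ and $(0,1)$, and $\beta_{k_0} = (u_1,u_2)_N$.
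	\item \label{A2} For each subgroup $\ell \subset U$ of order $p$, there is an extension $k_\ell/k$ with a henselian discrete valuation, a uniformizer $s$, and units $a,b$, with the following properties. The classes of $s,a,b$ are independent in $k_\ell^\times/p$. The images of $U$ and $\ell$ in $k_\ell^\times/p$ are $\langle s,a \rangle$ and $\langle a \rangle$. Finally, $\beta_{k_\ell} = (s,b)_q$.
	\item \label{A3} The class $\beta$ is split by a separable extension $M/k$ of degree $N$ which contains $u_1^{1/p}$ and $u_2^{1/p}$.
\end{enumerate}
\end{definition}

By \ref{A1} and Lemma~\ref{lem:totally_ramified}, $\beta$ has index $N$. The purpose of \ref{A2} is to prevent the field $M$ from being abelian of rank two.

\begin{proposition}
\label{prop:no_bicyclic}
Let $(u_1,u_2,\beta)$ be admissible. There is no Galois splitting $k \subseteq k' \subseteq L$ of $\beta$ whose group is abelian of rank at most $2$ and for which $u_1, u_2 \in L^{\times p}$.
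\end{proposition}

\begin{proof}
Suppose that there is one, with Kummer group $\Delta \subseteq k'^\times/N$. Since $[k':k]$ is prime to $p$, we may regard $U$ as a subgroup of $k'^\times/p$. Since $\mu_N \subseteq k'$, the $q$th power map $k'^\times/p \to k'^\times/N$ is injective. It carries $U$ into $\Delta[p]$, which has order at most $p^2$. Therefore
\[
	\Delta[p] = U^q, \qquad \Delta \simeq \Z/p^i \times \Z/p^j, \qquad i \geq j \geq 1, \quad i + j = n.
\]
As $n \geq 3$, the subgroup $\Delta^{p^{n-2}}$ has order $p$ if $j = 1$, and is trivial otherwise. In either case, we may choose a subgroup $\ell \subset U$ of order $p$ with
\begin{equation}
\label{eq:line}
	\Delta^{p^{n-2}} \subseteq \ell^q.
\end{equation}

Let $k_\ell, s, a, b$ be as in \ref{A2}. As in the proof of Lemma~\ref{lem:base_change}, choose a compositum $k'_\ell$ of $k_\ell$ and $k'$ which has degree prime to $p$ over $k_\ell$. Let $w$ be its discrete valuation. The classes of $s,a,b$ remain independent in $k_\ell'^\times/p$. In particular $\Delta[p]$, and hence $\Delta$, injects into $k_\ell'^\times/N$. So $L_\ell = L \otimes_{k'} k'_\ell$ is a field with Kummer group $\Delta$, and
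\begin{equation}
\label{eq:kernel}
	\ker\left(k_\ell'^\times/p \to L_\ell^\times/p\right) = \langle s,a \rangle.
\end{equation}

Let $c \in k'^\times$ represent an element of $\Delta$. Since $a$ is a unit, \eqref{eq:line} shows that $N$ divides $p^{n-2}w(c)$. Thus $p^2$ divides $w(c)$, and the ramification index of $L_\ell/k'_\ell$ divides $N/p^2$. If $e$ is the value of $s$ under the discrete valuation of $L_\ell$, it follows that $q \nmid e$.

On the other hand, $L_\ell$ splits $(s,b)_q$. By Lemma~\ref{lem:residue}, $\bar b^{e}$ is a $q$th power in the residue field of $L_\ell$. This field contains $\mu_N$ and $q \nmid e$, so $\bar b$ is a $p$th power in it. By Hensel's lemma, $b \in L_\ell^{\times p}$. This contradicts \eqref{eq:kernel}.
\end{proof}

\subsection{Closed points with local conditions}
\label{ssec:closed_points}

The following lemma is a form of the density of Hilbert sets, due to Geyer \cite{geyer}. We deduce it from Hilbert's irreducibility theorem, which holds for every function field of positive transcendence degree \cite[Theorem 13.4.2]{fj}.

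\begin{lemma}
\label{lem:closed_point}
Let $k$ be a function field of positive transcendence degree. Let $w_1, \dots, w_r$ be distinct discrete valuations on $k$, with henselizations $k_i$. Let $Y$ be a smooth, geometrically integral $k$-variety with $Y(k_i) \neq \emptyset$ for all $i$. There is a finite separable extension $k'/k$ with $Y(k') \neq \emptyset$ which embeds over $k$ in every $k_i$.
\end{lemma}

\begin{proof}
We may assume that $m = \dim Y > 0$. Some dense open $Y^\circ \subseteq Y$ is a finite \'etale cover of an open subset of $\A^m$, defined by a polynomial $f(X,T)$ which is monic and irreducible in $T$. By the implicit function theorem for henselian fields, $Y(k_i)$ is Zariski dense, and the image $\Omega_i \subseteq k_i^m$ of $Y^\circ(k_i)$ is nonempty and open.

By weak approximation, choose $c \in k^m$ lying in every $\Omega_i$, and $\pi \in k$ with $w_i(\pi) = 1$ for all $i$. For a positive integer $e$, define $\varphi \colon \A^{2m} \dashrightarrow \A^m$ by
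\[
	X_j = c_j + \pi^e \left( \frac{\pi}{Z_j^2 - \pi} + \frac{\pi}{W_j^3 - \pi} \right).
\]
For every $z \in k$, both $w_i(z^2 - \pi)$ and $w_i(z^3 - \pi)$ are at most $1$. So $\varphi$ is defined on all of $k^{2m}$, and for $e$ large it maps $k^{2m}$ into every $\Omega_i$.

The geometric generic fiber of $(Z_j,W_j) \mapsto X_j$ is an open subset of the fiber product of two rational covers of $\P^1$, of degrees $2$ and $3$. It is integral because these degrees are coprime. Hence $k(Z,W)/k(X)$ is a regular extension, and $f(\varphi(Z,W),T)$ is irreducible over $k(Z,W)$. By Hilbert's theorem, $f(\varphi(z),T)$ is irreducible over $k$ for some $z \in k^{2m}$. This polynomial is separable and has a root in each $k_i$, so it defines the required extension.
\end{proof}

\subsection{Existence of admissible triples}
\label{ssec:existence}

\begin{proposition}
\label{prop:existence}
Let $k$ be a function field of transcendence degree at least $2$. Some finite extension of $k$ carries an admissible triple.
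\end{proposition}

\begin{proof}
We may assume that $\mu_N \subseteq k$. Choose $p + 2$ distinct prime divisors on a normal model of $k$. Denote their valuations by $w_0$ and $w_\ell$, where $\ell$ runs over the lines in $(\Z/p)^2$. Each residue field $\kappa$ is a function field of positive transcendence degree. It has infinitely many discrete valuations, so $\kappa^\times/p$ is infinite.

For each $\ell$, choose a basis $(i,j), (i',j')$ of $\Z^2$ whose second vector spans $\ell$ modulo $p$. For $u_1,u_2 \in k^\times$, put
\[
	s_\ell = u_1^i u_2^j, \qquad a_\ell = u_1^{i'} u_2^{j'}.
\]
By weak approximation, we may choose $u_1,u_2$ so that:
\begin{itemize}
	\item At $w_0$, the element $u_1$ is a uniformizer, and $u_2$ is a unit whose residue is a uniformizer for a discrete valuation $\nu$ which is trivial on the ground field.
	\item At $w_\ell$, the element $s_\ell$ is a uniformizer, and $a_\ell$ is a unit whose residue is not a $p$th power.
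\end{itemize}
Choose a $w_\ell$-unit $b_\ell \in k$ such that $\bar a_\ell, \bar b_\ell$ are independent modulo $p$th powers. By weak approximation again, choose $g,h \in k^\times$ which agree, up to principal units, with $u_1,u_2$ at $w_0$, and with $s_\ell, b_\ell^p$ at each $w_\ell$. Put $\beta = (g,h)_N$. Principal units are $N$th powers in the henselizations $k_{w_0}$ and $k_{w_\ell}$, so
\begin{equation}
\label{eq:local_beta}
	\beta_{k_{w_0}} = (u_1,u_2)_N, \qquad \beta_{k_{w_\ell}} = (s_\ell, b_\ell^p)_N = (s_\ell,b_\ell)_q.
\end{equation}

Let $E = k(u_1^{1/p},u_2^{1/p})$. It has degree $p^2$, and remains a field over each of the $p+2$ henselizations. Over these fields, \eqref{eq:local_beta} shows that $\beta_E$ becomes
\[
	(u_1^{1/p},u_2^{1/p})_{N/p^2} \qquad \text{or} \qquad (s_\ell^{1/p},b_\ell)_{N/p^2}.
\]
Consider the variety of right ideals of reduced dimension $N/p^2$ in the symbol algebra $(g,h)_N$ over $E$. It is a form of a Grassmannian, and it has a point over a field if and only if the index of $\beta$ over that field divides $N/p^2$ \cite[Proposition 1.17]{kmrt}. Its Weil restriction $Y$ to $k$ is therefore smooth and geometrically integral, with a point over each henselization.

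Let $k'/k$ be the extension provided by Lemma~\ref{lem:closed_point}. We claim that $(u_1,u_2,\beta_{k'})$ is admissible over $k'$. The elements $u_1,u_2$ are independent in $k'^\times/p$, since $k' \subseteq k_{w_0}$. For \ref{A1}, take the henselization of $k_{w_0}$ with respect to the composite of $w_0$ and $\nu$. For \ref{A2}, take the fields $k_{w_\ell}$. Finally, $E' = E \otimes_k k'$ is a field, and $\ind(\beta_{E'})$ divides $N/p^2$. Let $M$ be a separable maximal subfield of the division algebra of class $\beta_{E'}$. Then $[M:k']$ divides $N$. It equals $N$, because $\beta_{k'}$ has index $N$ by \ref{A1}. This proves \ref{A3}.
\end{proof}

\section{Noncrossed products over Laurent series fields}
\label{sec:obstruction}

In view of Proposition~\ref{prop:existence}, the following theorem implies Theorem~\ref{thm:laurent_intro}.

\begin{theorem}
\label{thm:laurent}
Let $(u_1,u_2,\beta)$ be an admissible triple over a field $k$, and let $F = k\ls{x}\ls{t}$. The class
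\[
	\alpha = \beta + (u_1,t)_p + (u_2,x)_p \in \Br(F)
\]
has period and index $N$, and has no Galois splitting.
\end{theorem}

The plan is to show that a Galois splitting may be taken to be unramified, and then to apply Proposition~\ref{prop:no_bicyclic} to its residue fields. We give $F$ its usual henselian valuation $v$, with $v(t) = (1,0)$, $v(x) = (0,1)$, and residue field $k$.

\step{1} We compute the period and the index. Let $k_0$ be as in \ref{A1}, and let $F_0 = k_0\ls{x}\ls{t}$. It has a henselian valuation $\omega$ with value group $\Z^4$, under which $t,x,u_1,u_2$ map to the standard basis $e_1,e_2,e_3,e_4$. The first two coordinates of $\omega$ extend $v$. Since $N$ divides $q^2$, expanding the symbol on the right gives
\begin{equation}
\label{eq:single_symbol}
	\alpha_{F_0} = (u_1,u_2)_N + q\,(u_1,t)_N + q\,(u_2,x)_N = (u_1x^{-q},\, u_2t^q)_N.
\end{equation}
The two entries have values $e_3 - qe_2$ and $e_4 + qe_1$, which are independent modulo $p$. By Lemma~\ref{lem:totally_ramified}, $\alpha_{F_0}$ has index $N$. By the same lemma in degree $p$, we have $q\alpha_{F_0} \neq 0$. On the other hand, if $M$ is as in \ref{A3}, then the extension $M\ls{x}\ls{t}$ of degree $N$ splits $\alpha$. So $\alpha$ has period and index $N$.

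\step{2} Suppose that $F \subseteq F' \subseteq L$ is a Galois splitting of $\alpha$, with group $G$. We may assume that $G$ is not cyclic. Indeed, if $G$ is cyclic, then the division algebra of class $\alpha_{F'}$ is a symbol algebra, because $\mu_N \subseteq F'$. If $i,j$ are its generators, then $F'(i^p,j^q)$ is a Galois maximal subfield with group $\Z/q \times \Z/p$, and we replace $L$ with it.

\step{3} We show that $G$ is abelian of rank $2$, and that $L/F'$ is unramified. By Lemma~\ref{lem:base_change}, there is a Galois splitting $F_0 \subseteq F_0' \subseteq L \otimes_{F'} F_0'$ of $\alpha_{F_0}$ with group $G$. By \eqref{eq:single_symbol} and Lemma~\ref{lem:totally_ramified}, $G$ is abelian, and the Kummer group $\Delta$ of $L/F'$ is embedded by $c \mapsto \omega(c)/N$ in
\[
	H = \left\langle \frac{e_3 - qe_2}{N}, \frac{e_4 + qe_1}{N} \right\rangle \simeq (\Z/N)^2.
\]
Thus $G$ has rank $2$. Since $\Delta$ is noncyclic of order $N$, it is killed by $q$, and its image lies in
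\[
	H[q] = pH = \left\langle \frac{e_3}{q}, \frac{e_4}{q} \right\rangle \subseteq (\Q/\Z_{(p)})^4.
\]

On $F'$, the first two coordinates of $\omega$ give the unique extension of $v$. Hence $v(c) \in N\Z_{(p)}^2$ for every $c \in F'^\times$ representing an element of $\Delta$. The group $v(F'^\times)$ contains $\Z^2$ with index prime to $p$, so $v(c) \in N v(F'^\times)$. In other words, $\Delta$ is represented by units.

Let $k'$ and $\bar L$ be the residue fields of $F'$ and $L$ with respect to $v$. By Hensel's lemma, reduction embeds $\Delta$ in $k'^\times/N$. Therefore $\bar L = k'(\Delta^{1/N})$ is Galois over $k'$ with group $G$, and $v(L^\times) = v(F'^\times)$. The degree $[k':k]$ is prime to $p$.

\step{4} We show that $u_1,u_2 \in \bar L^{\times p}$ and $\beta_{\bar L} = 0$. The field $L$ is complete for the discrete valuation extending the $t$-adic one. Its residue field $L_1$ is a finite extension of $k\ls{x}$, and the residue field of $L_1$ is $\bar L$. The product of the ramification indices of these two discrete valuations is $[v(L^\times) : \Z^2]$. By Step 3, both indices are prime to $p$.

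Apply Lemma~\ref{lem:residue}(2) to the relation $\alpha_L = 0$. It shows that $u_1$ is a $p$th power in $L_1$, hence also in $L$ and in $\bar L$. Then $(u_1,t)_p$ vanishes over $L$, and Lemma~\ref{lem:residue}(1) gives
\[
	\beta + (u_2,x)_p = 0 \in \Br(L_1).
\]
The same argument over $L_1$ shows that $u_2$ is a $p$th power in $\bar L$, and then that $\beta_{\bar L} = 0$.

\step{5} By Steps 3 and 4, $k \subseteq k' \subseteq \bar L$ is a Galois splitting of $\beta$. Its group is abelian of rank $2$, and $u_1,u_2 \in \bar L^{\times p}$. This contradicts Proposition~\ref{prop:no_bicyclic}. \qed

\section{Noncrossed products over function fields}
\label{sec:function_fields}

In \S\ref{ssec:lifting}, we lift the algebra of Theorem~\ref{thm:laurent} along a discrete valuation. In \S\ref{ssec:proofs}, we find a suitable valuation on any function field of transcendence degree at least $4$, and prove the main results.

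\subsection{Lifting with fixed degree}
\label{ssec:lifting}

For $\chi \in \Ho^1(F,\Z/m)$ and $b \in F^\times$, we write $(\chi,b) \in \Br(F)$ for the class of the associated cyclic algebra. The symbol $(a,b)_m$ is of this form, with $\chi$ the Kummer character of $a$.

\begin{proposition}
\label{prop:lifting}
Let $v$ be a discrete valuation on a field $K$, with henselization $K^\h$, and let $m$ be invertible in the residue field. Let $A$ be a central simple algebra of degree $m$ over $K$, and let $M^\h/K^\h$ be a separable extension of degree $m$ which splits $A$. Let $\gamma \in \Br(K^\h)$ be a sum of classes $(\chi,b)$, where each $\chi \in \Ho^1(K^\h,\Z/m)$ vanishes over $M^\h$. Then there is a central simple algebra $B$ of degree $m$ over $K$ with
\[
	[B_{K^\h}] = [A_{K^\h}] + \gamma.
\]
\end{proposition}

\begin{proof}
Embed $M^\h$ in $A_{K^\h}$, and choose a primitive element. If $y \in A$ is close enough to it, then Krasner's lemma, applied to the reduced characteristic polynomials, shows that $K[y] \otimes_K K^\h \simeq M^\h$. So $M = K[y]$ is a separable field extension of degree $m$ which splits $A$.

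A class which is split by $M$ is represented by an algebra of degree $m$. It therefore suffices to lift each term $(\chi,b)$ of $\gamma$ to a class in $\Br(K)$ which is split by $M$.

The field $K^\h$ is a filtered union of finite separable extensions $E/K$, and $M^\h$ is the union of the fields $M \otimes_K E$. Galois cohomology commutes with such unions. So we may choose $E$ such that $\chi$ comes from a character $\chi_E \in \Ho^1(E,\Z/m)$ which vanishes over $M \otimes_K E$. Write
\[
	E \otimes_K K^\h = E_1 \times \dots \times E_r,
\]
where the $E_j$ are the henselizations of $E$ at the valuations over $v$, and $E_1 = K^\h$ corresponds to the inclusion $E \subseteq K^\h$. By weak approximation, there is $b' \in E^\times$ such that $b'/b$ is a principal unit in $E_1$, and $b'$ is a principal unit in $E_j$ for $j > 1$. Put
\[
	\delta = \cores_{E/K}(\chi_E,b') \in \Br(K).
\]
Corestriction commutes with base change. Since $\chi_E$ vanishes over $M \otimes_K E$, we get $\delta_M = 0$. Since principal units in each $E_j$ are $m$th powers, we also get
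\[
	\delta_{K^\h} = \sum_j \cores_{E_j/K^\h} (\chi_E,b')_{E_j} = (\chi,b). \qedhere
\]
\end{proof}

\begin{corollary}
\label{cor:valued}
Let $k$ be a field which carries an admissible triple. Let $K$ be a field of the same characteristic, with a discrete valuation whose residue field is $k(x)$. There is a central division algebra over $K$, of degree and period $N$, whose class has no Galois splitting.
\end{corollary}

\begin{proof}
Let $(u_1,u_2,(g,h)_N)$ be the triple, and let $t \in K$ be a uniformizer. By the Cohen structure theorem, the completion of $K$ is $k(x)\ls{t}$, so
\[
	K \subseteq K^\h \subseteq F = k\ls{x}\ls{t}.
\]
By Hensel's lemma, $\mu_N \subseteq K^\h$. Lift $g,h,u_1,u_2,x$ to units $\tilde g, \tilde h, \tilde u_1, \tilde u_2, \tilde x$ of $K$. In $F$, each lift differs from the original element by an $N$th power.

Since $(g,h)_N$ has index $N$, the extension $K^\h(\tilde g^{1/N})/K^\h$ has degree $N$. Apply Proposition~\ref{prop:lifting} to this extension and the algebra of $N \times N$ matrices. We obtain an algebra $A$ of degree $N$ over $K$ with $[A_{K^\h}] = (\tilde g,\tilde h)_N$.

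Next, let $M$ be as in \ref{A3}, and let $M^\h/K^\h$ be the unramified extension with residue field $M(x)$. It splits $A$ by Lemma~\ref{lem:residue}(1), and it contains $p$th roots of $\tilde u_1$ and $\tilde u_2$. A second application of Proposition~\ref{prop:lifting} gives an algebra $D$ of degree $N$ over $K$ with
\[
	[D_{K^\h}] = (\tilde g,\tilde h)_N + (\tilde u_1,t)_p + (\tilde u_2,\tilde x)_p.
\]
Then $[D_F]$ is the class $\alpha$ of Theorem~\ref{thm:laurent}. Hence $D$ is a division algebra of period $N$. By Lemma~\ref{lem:base_change}, a Galois splitting of $[D]$ would induce one of $\alpha$, so there is none.
\end{proof}

\subsection{Proofs of the main results}
\label{ssec:proofs}

The residue field required by Corollary~\ref{cor:valued} can be produced by blowing up.

\begin{lemma}
\label{lem:blowup}
Let $R$ be a regular local ring of dimension $2$, with fraction field $K$ and residue field $\kappa$. For every finite extension $k/\kappa$, there is a discrete valuation on $K$ with residue field $k(x)$.
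\end{lemma}

\begin{proof}
Let $t_1,t_2$ be regular parameters. The ring $R' = R[t_2/t_1]$ is regular, and $R'/(t_1) = \kappa[x]$. Its localization at $(t_1)$ is a discrete valuation ring with residue field $\kappa(x)$. This settles the case $k = \kappa$.

For an irreducible polynomial $P \in \kappa[x]$, the localization of $R'$ at the preimage of $(P)$ is a regular local ring of dimension $2$ with residue field $\kappa[x]/(P)$. Since $k/\kappa$ is a tower of simple extensions, repeating this operation reduces us to the case $k = \kappa$.
\end{proof}

\begin{theorem}
\label{thm:regular}
Let $R$ be a regular local ring of dimension $2$ containing a field, whose residue field $\kappa$ is a function field of transcendence degree at least $2$. The conclusions of Theorem~\ref{thm:main} and Corollary~\ref{cor:degrees} hold for the fraction field $K$ of $R$.

In particular, they hold for the fraction field of a power series ring in at least four variables over a field.
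\end{theorem}

\begin{proof}
Fix $p$ and $n \geq 3$. By Proposition~\ref{prop:existence}, some finite extension $k/\kappa$ carries an admissible triple. By Lemma~\ref{lem:blowup} and Corollary~\ref{cor:valued}, there is a division algebra $D$ over $K$, of degree and period $p^n$, whose class has no Galois splitting. This is the conclusion of Theorem~\ref{thm:main}.

Now let $m = p^n m'$ be invertible in $K$, with $p \nmid m'$. By Lemma~\ref{lem:blowup}, $K$ has a discrete valuation with residue field $\kappa(\mu_{m'})(x)$. Let $t$ be a uniformizer and let $\tilde x$ lift $x$. The symbol $(\tilde x,t)_{m'}$ over the henselization has period $m'$, since its residue does. By Proposition~\ref{prop:lifting}, it lifts to an algebra $B$ of degree $m'$ over $K$, which is then a division algebra. So $D \otimes_K B$ is a division algebra of degree $m$.

Suppose that $L$ is a Galois maximal subfield of $D \otimes_K B$, and let $K'$ be the fixed field of a Sylow $p$-subgroup of $\Gal(L/K)$. The field $L$ splits $D$, since $[D]$ is the $p$-primary part of $[D \otimes_K B]$. Thus $K \subseteq K' \subseteq L$ is a Galois splitting of $[D]$, a contradiction. This proves the conclusion of Corollary~\ref{cor:degrees}.

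For the last assertion, let $S$ be the power series ring in $x_1, \dots, x_d$, with $d \geq 4$. The localization of $S[x_2/x_1, \dots, x_d/x_1]$ at $(x_1, x_2/x_1)$ is regular of dimension $2$, and its residue field is a rational function field in $d - 2$ variables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:degrees}]
Let $X$ be an integral affine variety with function field $K$, of dimension $d \geq 4$. Its regular locus is a dense open subset, and so contains a point of codimension $2$. The residue field of this point has transcendence degree $d - 2 \geq 2$. We apply Theorem~\ref{thm:regular} to its local ring.
\end{proof}

\begin{thebibliography}{KMRT98}

\bibitem[Ami72]{amitsur}
S.~A. Amitsur, \emph{On central division algebras}, Israel J. Math. \textbf{12} (1972), 408--420.

\bibitem[ABGV11]{abgv}
A.~Auel, E.~Brussel, S.~Garibaldi, and U.~Vishne, \emph{Open problems on central simple algebras}, Transform. Groups \textbf{16} (2011), 219--264.

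\bibitem[Bru95]{brussel}
E.~Brussel, \emph{Noncrossed products and nonabelian crossed products over $\Q(t)$ and $\Q\ls{t}$}, Amer. J. Math. \textbf{117} (1995), 377--393.

\bibitem[BMT11]{bmt}
E.~Brussel, K.~McKinnie, and E.~Tengan, \emph{Indecomposable and noncrossed product division algebras over function fields of smooth $p$-adic curves}, Adv. Math. \textbf{226} (2011), 4316--4337.

\bibitem[CTS77]{cts}
J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{La $R$-\'equivalence sur les tores}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977), 175--229.

\bibitem[Coy12]{coyette}
C.~Coyette, \emph{Mal'cev--Neumann rings and noncrossed product division algebras}, J. Algebra Appl. \textbf{11} (2012), 1250052.

\bibitem[EP05]{ep}
A.~J. Engler and A.~Prestel, \emph{Valued fields}, Springer Monographs in Mathematics, Springer, Berlin, 2005.

\bibitem[FJ08]{fj}
M.~D. Fried and M.~Jarden, \emph{Field arithmetic}, third ed., Springer, Berlin, 2008.

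\bibitem[Gey78]{geyer}
W.-D. Geyer, \emph{Galois groups of intersections of local fields}, Israel J. Math. \textbf{30} (1978), 382--396.

\bibitem[GS17]{gs}
P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, second ed., Cambridge University Press, Cambridge, 2017.

\bibitem[HNS13]{hns}
T.~Hanke, D.~Neftin, and J.~Sonn, \emph{Noncrossed product bounds over Henselian fields}, Algebra Number Theory \textbf{7} (2013), 837--855.

\bibitem[JW86]{jw}
B.~Jacob and A.~R. Wadsworth, \emph{A new construction of noncrossed product algebras}, Trans. Amer. Math. Soc. \textbf{293} (1986), 693--721.

\bibitem[KMRT98]{kmrt}
M.-A. Knus, A.~Merkurjev, M.~Rost, and J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc. Colloq. Publ., vol.~44, Providence, RI, 1998.

\bibitem[RY01]{ry}
Z.~Reichstein and B.~Youssin, \emph{Splitting fields of $G$-varieties}, Pacific J. Math. \textbf{200} (2001), 207--249.

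\bibitem[RS92]{rs}
L.~H. Rowen and D.~J. Saltman, \emph{Prime to $p$ extensions of division algebras}, Israel J. Math. \textbf{78} (1992), 197--207.

\bibitem[TA85]{ta}
J.-P. Tignol and S.~A. Amitsur, \emph{Kummer subfields of Malcev--Neumann division algebras}, Israel J. Math. \textbf{50} (1985), 114--144.

\bibitem[TW87]{tw}
J.-P. Tignol and A.~R. Wadsworth, \emph{Totally ramified valuations on finite-dimensional division algebras}, Trans. Amer. Math. Soc. \textbf{302} (1987), 223--250.

\end{thebibliography}

\end{document}
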